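\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem*{defA}{Definition A}
\newtheorem*{defB}{Definition B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Combination along homomorphisms]{Combination theorems along homomorphisms in pinched negative curvature}
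\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a combination theorem for discrete isometry groups of pinched Hadamard manifolds in which the two groups are glued along a homomorphism. The homomorphism need not be injective or respect the geometry, and the pinching is preserved up to an arbitrarily small error. It follows that every torsion-free convex cocompact group embeds quasi-convexly in a convex cocompact group with property (T). We also construct complete $4$-manifolds with curvature close to $-1$ whose fundamental groups are finitely generated, have no nontrivial finite quotients, and have unsolvable word problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Hadamard manifold is \emph{pinched} if its sectional curvature lies between two negative constants. A discrete group of its isometries is \emph{convex cocompact} if it acts cocompactly on a nonempty closed convex set. Combination theorems are one of the few general ways to produce such groups. In the form proved by Traaseth and Weisman \cite{TW}, which extends the work of Klein and Maskit, they start with two groups acting on one space in ping-pong position, and show that these generate an amalgam over their intersection.

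This framework has two limitations. The two groups must induce the same action of the amalgamated subgroup, and the construction never adds a relation to either group. Here we remove both, at the cost of changing the Hadamard manifold. For a subgroup $J<G$ and a homomorphism $\phi:J\to H$, we write
\[
G*_\phi H=(G*H)/\ncl{\,j^{-1}\phi(j): j\in J\,}
\]
for the pushout. It is an amalgamated free product when $\phi$ is injective, and it is the quotient $G/\ncl{\ker\phi}$ when $\phi$ is surjective. Our two main results are the following.

\begin{thmA}
Let $X$ and $X'$ be Hadamard manifolds with curvature in $[-b^2,-a^2]$, where $0<a\le b$. Let $J<\Isom(X)$ and $H<\Isom(X')$ be torsion-free discrete groups, with $J$ convex cocompact, and let $\phi:J\to H$ be a tangential homomorphism. For every $\eps\in(0,a^2)$ there is $R>0$ such that, whenever $J$ has an $R$-collar in a torsion-free discrete group $G<\Isom(X)$, the following hold:
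\begin{enumerate}[label=(\roman*)]
\item $G*_\phi H$ acts freely, properly and isometrically on a Hadamard manifold with curvature in $[-b^2-\eps,-a^2+\eps]$.
\item $H$ embeds in $G*_\phi H$, and preserves a totally geodesic copy of $X'$ on which it has its original action.
\item If $G$ and $H$ are convex cocompact, then so is $G*_\phi H$.
\end{enumerate}
\end{thmA}

\begin{thmB}
Let $n\ge4$ and $\eps\in(0,1)$. Among the finitely generated fundamental groups of complete $n$-manifolds with curvature in $[-1-\eps,-1+\eps]$, there are:
\begin{enumerate}[label=(\roman*)]
\item continuum many non-isomorphic groups with no proper subgroup of finite index;
\item a recursively presented group with no proper subgroup of finite index and with unsolvable word problem;
\item a non-Hopfian group.
\end{enumerate}
\end{thmB}

The terms ``tangential'' and ``$R$-collar'' are defined at the start of Section~\ref{sec:A}. The first asks that $\phi$ match the stable tangent bundles. The second holds in a finite-index subgroup of $G$ whenever $J$ is \emph{separable}, that is, an intersection of finite-index subgroups.

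Let $\mathcal C$ be the class of torsion-free groups which act convex cocompactly on some pinched Hadamard manifold. If we do not keep track of the pinching, the condition on tangent bundles disappears.

\begin{corollary}\label{cor:abstract}
Let $G,H\in\mathcal C$, let $J<G$ be quasi-convex and separable, and let $\phi:J\to H$ be any homomorphism. Then $G$ has a finite-index subgroup $G'$ containing $J$ such that $G'*_\phi H$ belongs to $\mathcal C$ and contains $H$ as a quasi-convex subgroup.
\end{corollary}

\subsection{Special case: $G$ is a quaternionic hyperbolic lattice}

Cocompact lattices in $\Sp(n,1)$, $n\ge2$, have property (T) and are superrigid. By work of Corlette \cite{Cor}, Hern\'andez \cite{Her} and Mok-Siu-Yeung \cite{MSY}, if such a lattice acts on a Hadamard manifold with curvature in $[-4,-1]$, fixing no point in the manifold or at infinity, then it preserves a totally geodesic copy of quaternionic hyperbolic space. Theorem A shows that, just outside this range, the actions of these lattices are universal.

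\begin{corollary}\label{cor:sp}
Let $n\ge2$ and $\eps\in(0,1)$.
\begin{enumerate}[label=(\roman*)]
\item Every group in $\mathcal C$ is a quasi-convex subgroup of a group in $\mathcal C$ which is a quotient of a cocompact lattice in $\Sp(n,1)$, and therefore has property (T).
\item Let $H$ be the fundamental group of a complete orientable manifold with curvature in $[-4,-1]$, and suppose $H$ is finitely generated. Then some cocompact lattice in $\Sp(n,1)$ acts on a Hadamard manifold with curvature in $[-4-\eps,-1+\eps]$, with infinite kernel and with discrete image containing $H$. The image is convex cocompact if $H$ is.
\item Some cocompact lattice in $\Sp(n,1)$ has a discrete, faithful, geometrically infinite action on a Hadamard manifold with curvature in $[-4-\eps,-1+\eps]$.
\end{enumerate}
\end{corollary}

\subsection{Earlier combination and filling theorems}

Wide collars and separability drive the virtual combination theorems of Gitik \cite{Git} and Baker-Cooper \cite{BC}. Like \cite{TW}, these results produce amalgams acting on the original space.

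Adding relations is the subject of Dehn filling. Its coarse theory is well developed \cite{Ols,Osi,GM}, and there are CAT($-1$) versions \cite{FM}. These methods do not produce smooth metrics. The difference matters, because some infinite hyperbolic groups fix a point whenever they act on a Hadamard manifold \cite{Wan,IN}. The classical Riemannian filling, the Gromov-Thurston $2\pi$-theorem \cite{BH}, applies to cusps. Theorem A fills an arbitrary convex cocompact subgroup, with any quotient that itself acts on a pinched Hadamard manifold as in the theorem. See \cite{Bel} for a survey of open negatively curved manifolds.

The closest predecessor of Theorem B is Kapovich's counterexample to Selberg's lemma in variable curvature \cite{Kap}. He takes a hyperbolic manifold with finitely generated fundamental group and infinitely many cusps, and closes them up with orbifold loci of growing order. We borrow his strategy of operating at infinitely many places in an infinite cover; choosing the places freely is also the idea behind \cite{Lea}. Our surgery kills a closed geodesic outright and creates no torsion. Dimension $4$ is optimal, since finitely generated $3$-manifold groups are finitely presented and residually finite.

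\subsection{Limitations and possible generalizations}

The manifolds in Theorem A have infinite volume and, in general, larger dimension than $X$ and $X'$. We prove part (iii) for convex cocompact groups only, and do not address geometrical finiteness in the presence of cusps. The groups in Theorem B are given by infinite presentations, and we do not obtain a finitely presented example with unsolvable word problem.

\subsection{Tools used in the proof}

We remove a convex core for $J$ from $X/G$, and use the collar to make the metric near the resulting boundary $\Sigma$ an exponentially warped product. Slow deformations of this kind go back to Farrell-Jones \cite{FJ89,FJ94} and Ontaneda \cite{Ont}. Our version (Proposition~\ref{prop:neck}) works in any pinched metric and needs no bounds on derivatives of the curvature.

After we add dimensions by a Bishop-O'Neill warped product \cite{BO}, this neck looks like a thin half-tube around a copy of $\Sigma$ in the conformal boundary of an asymptotically hyperbolic manifold. We embed $\Sigma$ at infinity in a similar extension of $X'/H$, in the homotopy class given by $\phi$, and glue along the half-tube. When $\Sigma$ is replaced by a point, this gluing is the boundary connected sum of Mazzeo-Pacard \cite{MP}.

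\section{Convexity and curvature}\label{sec:background}

This section collects the geometric facts we need, and ends with the key deformation of a funnel. All metrics are smooth, and ``curvature'' means sectional curvature. We call a complete pinched manifold convex cocompact if its deck group is.

\subsection{Convex cocompactness}

\begin{lemma}\label{lem:smooth}
Let $Z$ be a compact, connected, locally convex subset of a Riemannian manifold whose curvature is negative near $Z$. Then $Z$ has a compact neighborhood $C$ which deformation retracts to $Z$, and whose boundary is smooth with positive definite second fundamental form.
\end{lemma}

\begin{proof}
Say the curvature is at most $-a^2$ near $Z$, and let $d$ be the distance to $Z$. For small $\rho$, each point of $U=\{0<d<\rho\}$ is joined to $Z$ by a unique shortest segment. By comparison with the hyperbolic plane, $f=\sinh(ad)$ satisfies $f''\ge a^2f$ in the weak sense along unit-speed geodesics in $U$. Greene and Wu \cite{GW} proved that a continuous function which is locally uniformly convex in this sense is a uniform limit of smooth functions with positive definite Hessian.

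Choose such a function $f_1$ on $U$ within $\mu=\sinh(a\rho)/10$ of $f$, and a regular value $c\in(4\mu,5\mu)$. Put $C=Z\cup\{f_1\le c\}$. This is a compact neighborhood of $Z$ with the required boundary. By convexity of $f_1$, it contains the shortest segment from each of its points to $Z$.
\end{proof}

Suppose $J$ is torsion-free and acts cocompactly on a closed convex set $\widetilde Z\subset X$, where $X$ has curvature in $[-b^2,-a^2]$. Apply the lemma to $Z=\widetilde Z/J$, and put $\Sigma=\partial C$. The preimage of $C$ in $X$ is connected and locally convex, hence convex. So the complement of the interior of $C$ in $X/J$ is a \emph{funnel} $\Sigma\times[0,\infty)$, with metric $dr^2+g_r$. By Riccati comparison, the principal curvatures of $\Sigma\times\{r\}$ lie in
\begin{equation}\label{eq:riccati}
[\,a\tanh(ar),\ b\coth(br)\,].
\end{equation}

By a \emph{convex exhaustion} we mean a smooth positive function with compact sublevel sets whose Hessian is positive definite outside a compact set.

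\begin{lemma}\label{lem:exhaust}
A complete connected pinched manifold with finitely generated fundamental group is convex cocompact if and only if it has a convex exhaustion.
\end{lemma}

\begin{proof}
In the convex cocompact case, take a positive function equal to $e^r$ on the funnel. Conversely, let $u$ be a convex exhaustion and $c$ a large regular value. The set $\{u\le c\}$ is compact and locally convex, and one of its components contains loops generating the fundamental group. The preimage of that component in the universal cover is connected, hence convex.
\end{proof}

\subsection{Hyperbolic extensions}

Let $\bar g$ be a metric, let $x$ be a positive function, and put $g=x^{-2}\bar g$. The standard formulas for a conformal change give, for each tangent plane $P$,
\begin{align}
K_g(P)&=x^2K_{\bar g}(P)+x\tr_P\bar\nabla^2x-|dx|^2,\label{eq:conf}\\
\nabla^2(1/x)&=x^{-3}|dx|^2\,\bar g-x^{-2}\,\bar\nabla^2x.\label{eq:hess}
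\end{align}
Norms and traces on the right are taken with respect to $\bar g$.

Let $S^k_+$ be the open upper unit hemisphere, with height function $\xi$, so that $(S^k_+,\xi^{-2}g_{S^k})$ is $\Hyp^k$. For a Riemannian manifold $F$, set
\[
F^{(k)}=\bigl(S^k_+\times F,\ \xi^{-2}(g_{S^k}+g_F)\bigr).
\]
This is the warped product $\Hyp^k\times_{\cosh t}F$, where $t$ is the distance to the pole and $\cosh t=1/\xi$. It is complete if $F$ is, and $\{\xi=1\}$ is a totally geodesic copy of $F$.

\begin{lemma}\label{lem:ext}
If $a\le1\le b$ and $F$ has curvature in $[-b^2,-a^2]$, then so does $F^{(k)}$. If $w$ is a convex exhaustion of $F$, then $w/\xi$ is a convex exhaustion of $F^{(k)}$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:conf} to the product metric, for which $\bar\nabla^2\xi=-\xi g_{S^k}$ and $|d\xi|^2=1-\xi^2$. Let $\mu_1,\mu_2\in[0,1]$ be the eigenvalues of $g_{S^k}$ on $P$. Then
\[
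K(P)=-1+\xi^2(1-\mu_1)(1-\mu_2)(K_F+1),
\]
where $K_F$ is evaluated on the projection of $P$, and the last term vanishes if that projection is degenerate. Thus $K(P)$ is a convex combination of $-1$ and $K_F$.

With $f=1/\xi$, the warped product formulas give
\[
\nabla^2(fw)=fw\,g_{\Hyp^k}+f\bigl(\nabla^2w+(f^2-1)w\,g_F\bigr).
\]
This is positive definite wherever $\nabla^2w$ is. Over the remaining compact subset of $F$, it is positive definite once $f$ is large.
\end{proof}

\subsection{Reshaping a funnel}

Let $g=dr^2+g_r$ be a metric on the product of a closed manifold $\Sigma$ with an interval. Let $A$ be the shape operator of the level sets, so that $\partial_rg_r=2g_r(A\cdot,\cdot)$. We consider metrics
\[
\tilde g=d\rho^2+\beta(\rho)^2g_{r(\rho)},\qquad\text{and write}\quad v=r',\quad\lambda=\beta'/\beta.
\]
Every tangent plane has a $\tilde g$-orthonormal basis $\{U/\beta,\ cV/\beta+s\partial_\rho\}$, where $U,V\in T\Sigma$ are $g_r$-orthonormal and $c^2+s^2=1$. (If $\dim\Sigma=1$, then $c=0$ and the terms involving $V$ are omitted.) For a self-adjoint operator $B$, let $D(B)$ be the determinant of the form $g_r(B\cdot,\cdot)$ on the span of $U,V$. Put $\alpha=g_r(AU,U)$, and let $Q(W_1,W_2)=K_g(W_1,W_2)\,|W_1\wedge W_2|_g^2$.

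\begin{lemma}\label{lem:formula}
The $\tilde g$-curvature of this plane is
\begin{equation}\label{eq:main}
\begin{split}
\tilde K={}&Q\Bigl(U,\tfrac c\beta V+sv\,\partial_r\Bigr)-c^2\bigl[D(vA+\lambda)-\beta^{-2}D(A)\bigr]\\
&-s^2\bigl[2v\lambda\alpha+\lambda^2+v'\alpha+\lambda'\bigr].
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
The Gauss, Codazzi and Riccati equations for $g$ give
\[
Q(U,pV+q\partial_r)=p^2\bigl[K_{g_r}(U,V)-D(A)\bigr]+2pq\,\Theta-q^2g_r\bigl((\partial_rA+A^2)U,U\bigr),
\]
where $\Theta$ is, up to a universal sign, $g_r((\nabla_UA)V-(\nabla_VA)U,U)$.

For $\tilde g$ the shape operator is $\tilde A=vA+\lambda$. The metrics $g_r$ and $\beta^2g_r$ on a level set have the same connection, and $v,\lambda$ are constant on that level set. The same equations therefore give
\[
\tilde K=c^2\bigl[\beta^{-2}K_{g_r}(U,V)-D(\tilde A)\bigr]+2cs\,v\beta^{-1}\Theta-s^2g_r\bigl((\tilde A'+\tilde A^2)U,U\bigr).
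\]
Now substitute $\tilde A'+\tilde A^2=v^2(\partial_rA+A^2)+(2v\lambda+v')A+\lambda^2+\lambda'$, and compare with the first formula at $p=c/\beta$, $q=sv$.
\end{proof}

The next proposition says that, moving inwards through a long funnel, we can arrive at an exponentially warped neck over any metric we like.

\begin{proposition}\label{prop:neck}
Let $0<a\le1\le b$. Suppose $g=dr^2+g_r$ on $\Sigma\times[0,\infty)$ has curvature in $[-b^2,-a^2]$, and all eigenvalues of $A$ lie in $[a,b]$. Let $h$ be a metric on $\Sigma$ and let $\eps>0$. For every sufficiently small $\delta>0$, there are $R_1>0$, $\rho_1>2$ and a metric $\tilde g$ on $\Sigma\times[0,\rho_1]$ such that:
\begin{enumerate}
\item the curvature of $\tilde g$ lies in $[-b^2-\eps,-a^2+\eps]$;
\item $\tilde g=y^{-2}(dy^2+h)$ on $\Sigma\times[0,2]$, where $y=4\delta e^{-\rho}$;
\item $\tilde g=g$ near $\rho=\rho_1$, under the identification $r=\rho-\rho_1+R_1$.
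\end{enumerate}
\end{proposition}

\begin{proof}
Fix a small $\eta>0$ and assume $4\delta\le\eta$. The implied constants below depend only on $a,b,g_0$ and $h$. On $[0,2]$ we take $\tilde g=d\rho^2+\beta^2h$ with $\beta=e^\rho/(4\delta)$, which gives (2). We continue outwards in three stages. In the first two, $\lambda\ge0$, so $\beta\ge1/\eta$.

\subsubsection*{Stage 1: from $h$ to $g_0$}
Put $h_\tau=(1-\tau)h+\tau g_0$. Keep $\lambda=1$, and use the metric $d\rho^2+\beta^2h_{\tau(\rho)}$. Here $\tau$ increases from $0$ to $1$, is constant near both ends, and satisfies $|\tau'|,|\tau''|\le\eta$. Apply \eqref{eq:main} to the metric $d\tau^2+h_\tau$ on the compact manifold $\Sigma\times[0,1]$. It gives $\tilde K=-1+O(\eta)$.

\subsubsection*{Stage 2: restoring the shape operator}
Now use $d\rho^2+\beta^2g_{r(\rho)}$, starting from $r=0$. Let $v$ increase from $0$ to $1$, constant near both ends and with $|v'|\le\eta$, and let $\lambda=1-v$. The first term of \eqref{eq:main} equals $-\kappa^2(c^2\beta^{-2}+s^2v^2)$ for some $\kappa\in[a,b]$. Hence
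\[
\tilde K=-c^2D(vA+1-v)-s^2\bigl[v^2\kappa^2+2v(1-v)\alpha+(1-v)^2\bigr]+O(\eta).
\]
Both $D(vA+1-v)$ and the bracket lie between $(va+1-v)^2\ge a^2$ and $(vb+1-v)^2\le b^2$.

\subsubsection*{Stage 3: restoring the scale}
Keep $v=1$. Let $\beta$ decrease to $1$, constant near both ends and with $|\lambda|,|\lambda'|\le\eta$. This is possible on a long enough interval. Then
\[
\tilde K=-c^2\bigl[\beta^{-2}\kappa^2+(1-\beta^{-2})D(A)\bigr]-s^2\kappa^2+O(\eta),
\]
and the bracket lies in $[a^2,b^2]$ because $\beta\ge1$.

At the end $v=\beta=1$, which gives (3). Taking $\eta$ small gives (1).
\end{proof}

\section{Theorem A}\label{sec:A}

We begin with the hypotheses of the theorem.

\begin{defA}[Collars and tangential homomorphisms]
Let $J<\Isom(X)$ be torsion-free and convex cocompact, and fix a nonempty closed convex set $\widetilde Z\subset X$ on which $J$ acts cocompactly.
\begin{enumerate}
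\item If $G$ is a discrete group containing $J$, then $J$ has an \emph{$R$-collar} in $G$ if $d(\widetilde Z,g\widetilde Z)>2R$ for every $g\in G\setminus J$.
\item Let $N=X'/H$. A homomorphism $\phi:J\to H$ is induced by a smooth map $f:X/J\to N$, unique up to homotopy. We call $\phi$ \emph{tangential} if $T(X/J)$ and $f^*TN$ become isomorphic after adding trivial bundles, possibly of different ranks.
\end{enumerate}
\end{defA}

\begin{remark}\label{rem:sep}
Condition (1) implies that the closed $R$-neighborhood of $\widetilde Z/J$ in $X/J$ embeds in $X/G$. By discreteness and cocompactness, the elements violating (1) form finitely many double cosets $JgJ$. If $J$ is separable in $G$, some finite-index subgroup $G'$ contains $J$ and misses representatives of these double cosets. Then $J$ has an $R$-collar in $G'$.
\end{remark}

For the rest of the section we fix $X,X',J,H,\phi$ and $\eps$ as in Theorem A. After rescaling, $a\le1\le b$. Choose $0<a_1<a$ and $b_1>b$ with $a^2-a_1^2<\eps/2$ and $b_1^2-b^2<\eps/2$.

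Let $C\subset X/J$ be given by Lemma~\ref{lem:smooth}, and put $\Sigma=\partial C$. If $\Sigma$ is empty, then $X/J$ is compact, a wide collar forces $G=J$, and there is nothing to prove. So assume $\Sigma\neq\varnothing$; it may be disconnected. By \eqref{eq:riccati}, after replacing $C$ with a metric neighborhood of itself, all principal curvatures in the funnel lie in $[a_1,b_1]$.

\subsection{Placing $\Sigma$ at infinity}

Choose $m>2\dim\Sigma+2$ and an embedding $e:\Sigma\to S^{m-1}$. Then
\[
\iota=(e,f|_\Sigma):\Sigma\to S^{m-1}\times N
\]
is an embedding. Let $h$ be the metric it induces on $\Sigma$, let $\nu$ be its normal bundle, and let $k$ be the rank of $\nu$. We have
\[
\nu\oplus T\Sigma\oplus\R\cong\R^m\oplus f^*TN|_\Sigma,\qquad T\Sigma\oplus\R\cong T(X/J)|_\Sigma.
\]
Since $\phi$ is tangential, $\nu$ is stably trivial. Since $k>\dim\Sigma$, it is trivial. Fix an orthonormal trivialization.

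We regard $S^{m-1}\times N$ as the boundary of $\overline{S^m_+}\times N$. Write $x$ for the height function on this hemisphere and $\bar g_1$ for the product metric, so that the metric of $N^{(m)}$ is $x^{-2}\bar g_1$. Near the boundary,
\[
\bar g_1=\frac{dx^2}{1-x^2}+(1-x^2)g_{S^{m-1}}+g_N.
\]
The normal exponential map of $\iota(\Sigma)$ in $S^{m-1}\times N$, together with $x$, gives coordinates $(p,z,x)\in\Sigma\times\R^k\times[0,\infty)$ near $\iota(\Sigma)$. Put
\[
y=\sqrt{x^2+|z|^2},\qquad\bar g_0=h+|dz|^2+dx^2.
\]
The smooth metrics $\bar g_0$ and $\bar g_1$ agree at every point of $\{y=0\}$.

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. For small $\delta>0$, consider the shell
\[
\mathcal S=\{x>0,\ \delta<y<4\delta\}
\]
with the metric $x^{-2}\bar g$, where $\bar g=\bar g_0+\chi(y/\delta)(\bar g_1-\bar g_0)$.

\begin{lemma}\label{lem:shell}
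The curvature of $x^{-2}\bar g$ on $\mathcal S$ is $-1+O(\delta)$.
\end{lemma}

\begin{proof}
Cover $\Sigma$ by finitely many charts. On $\mathcal S$, the tensor $\bar g_1-\bar g_0$ is $O(\delta)$ and has bounded derivatives. The $j$-th derivatives of $\chi(y/\delta)$ are $O(\delta^{-j})$. So
\[
\bar g-\bar g_0=O(\delta),\qquad\partial\bar g=O(1),\qquad\partial^2\bar g=O(\delta^{-1}).
\]
It follows that $K_{\bar g}=O(\delta^{-1})$, $\bar\nabla^2x=O(1)$ and $|dx|^2=1+O(\delta)$. As $x<4\delta$, the claim follows from \eqref{eq:conf}.
\end{proof}

Fix $\delta<1/8$ so small that the coordinates above are defined on $\{y\le4\delta\}$, the error in Lemma~\ref{lem:shell} is less than $\eps$, and Proposition~\ref{prop:neck} applies to the funnel of $X/J$ with the data $a_1,b_1,h,\eps/2$. Let $R_1$ be given by that proposition. Choose $R$ so that the $R$-neighborhood of $\widetilde Z/J$ contains the $(R_1+1)$-neighborhood of $C$. None of these choices involves $G$.

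\subsection{The combined manifold}

Now suppose $J$ has an $R$-collar in $G$, and put $M=X/G$. The set $C\cup(\Sigma\times[0,R_1+1])$ embeds in $M$. Remove the interior of $C$ from $M$, and replace $\Sigma\times[0,R_1]$ with the cylinder from Proposition~\ref{prop:neck}. Call the result $E$. It is a metrically complete manifold with boundary $\Sigma$ and curvature in $[-b^2-\eps,-a^2+\eps]$. It contains a \emph{neck} $\Sigma\times\{\delta\le y\le4\delta\}$ with metric $y^{-2}(dy^2+h)$, and $\partial E=\{y=4\delta\}$.

Over the neck, the metric of $E^{(k)}$ is
\[
\frac{g_{S^k}+y^{-2}(dy^2+h)}{\xi^2}=\frac{dy^2+y^2g_{S^k}+h}{(y\xi)^2}.
\]
Read $y$ and the point of $S^k_+$ as polar coordinates for $(z,x)\in\R^k\times(0,\infty)$. Then $x=y\xi$, and this metric is exactly $x^{-2}\bar g_0$. So the part of $E^{(k)}$ over the open neck is identified with $\mathcal S$. We define
\[
Y=(\operatorname{Int}E)^{(k)}\ \cup_{\mathcal S}\ \bigl(N^{(m)}\setminus\{y\le\delta\}\bigr).
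\]
The frontier of $\mathcal S$ is $\{y=\delta\}$ in the first piece and $\{y=4\delta\}$ in the second, so $Y$ is a Hausdorff manifold. We give it the metric $x^{-2}\bar g$ on $\mathcal S$, and the metrics of the two pieces elsewhere. These fit together smoothly, because $\bar g=\bar g_0$ for $y\le2\delta$ and $\bar g=\bar g_1$ for $y\ge3\delta$.

\begin{proof}[Proof of (i) and (ii) in Theorem A]
(i) The curvature bounds follow from Lemmas~\ref{lem:ext} and~\ref{lem:shell}.

To see that $Y$ is complete, note that $x\le y$, so $\log y$ has bounded gradient on $\mathcal S$. A path of finite length therefore passes between $\{y=2\delta\}$ and $\{y=3\delta\}$ only finitely many times. Eventually it stays in the closed subset of $E^{(k)}$ bounded by $\{y=3\delta\}$, or in the closed subset of $N^{(m)}$ bounded by $\{y=2\delta\}$. On each of these the metric is bi-Lipschitz to the original complete metric, so the path converges.

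Next we identify the homotopy type. The first piece of $Y$ is homotopy equivalent to $E$, and $\mathcal S$ is homotopy equivalent to $\Sigma$. Increasing $x$ deformation retracts the second piece onto $\{x\ge1/2\}$, and hence onto $N$. Under these equivalences, the inclusions of $\mathcal S$ become $\Sigma\hookrightarrow E$ and $f|_\Sigma$. So $Y$ is the homotopy pushout of $E\leftarrow\Sigma\to N$.

On the other hand, $M$ is the homotopy pushout of $E\leftarrow\Sigma\to C$, and $f|_\Sigma$ extends to $f:C\to N$. Pasting the two squares shows that $Y$ is the homotopy pushout of
\[
M\longleftarrow C\xrightarrow{\ f\ }N.
\]
These three spaces are connected, so $\pi_1Y=G*_\phi H$ by van Kampen's theorem. The universal cover of $Y$ is the required Hadamard manifold.

(ii) The gluing takes place in $\{x\le4\delta\}$, so $\{x=1\}$ is still a complete totally geodesic copy of $N$ in $Y$. In negative curvature such a submanifold is $\pi_1$-injective, and its lifts are totally geodesic copies of $X'$.
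\end{proof}

\subsection{Convex cocompactness of the pushout}

\begin{proof}[Proof of (iii) in Theorem A]
By Lemma~\ref{lem:exhaust}, $M$ and $N$ have convex exhaustions, which we may change freely on compact sets. Since $E$ agrees with $M$ outside a compact set, it has a convex exhaustion $w_E$ equal to $1/y$ on the neck. Choose a convex exhaustion $w_N$ of $N$ equal to $1$ on the projection of $\{y\le4\delta\}$.

The functions $w_E/\xi$ and $w_N/x$ both equal $1/x$ on $\mathcal S$. Together they define a smooth function $u$ on $Y$ with compact sublevel sets. By Lemma~\ref{lem:ext}, the Hessian of $u$ is positive definite outside the union of a compact set and $\{2\delta\le y\le3\delta\}$. On the latter region $\bar g$ extends smoothly to $x=0$, so \eqref{eq:hess} shows that the Hessian is positive definite for small $x$. Thus $u$ is a convex exhaustion. Since $G*_\phi H$ is finitely generated, Lemma~\ref{lem:exhaust} completes the proof.
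\end{proof}

\section{Consequences of Theorem A}

\subsection{Removing the tangential hypothesis}

The following is a variant of Anderson's theorem on negatively curved vector bundles \cite{And}.

\begin{lemma}\label{lem:par}
Every group in $\mathcal C$ is the fundamental group of a parallelizable convex cocompact pinched manifold.
\end{lemma}

\begin{proof}
Let $M$ be a convex cocompact pinched manifold with compact convex core $Z$. Let $V$ be the total space of a vector bundle whose sum with $TM$ is trivial, so that $V$ is parallelizable. Give $V$ a connection metric, and multiply it by $e^{2\Lambda|z|^2}$, where $|z|$ is the fiber norm. The zero section remains a totally geodesic copy of $M$. At its points, the conformal factor lowers the curvature of a plane by $2\Lambda$ times the trace of the fiber metric on that plane. Planes tangent to $M$ are already negatively curved. By compactness, for large $\Lambda$ the curvature is negative near $Z$.

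Lemma~\ref{lem:smooth} now gives a compact negatively curved neighborhood $W\simeq Z$ in $V$ with strictly convex boundary. Let $x$ be a smooth, concave, nondecreasing function of the distance to $\partial W$, which equals that distance near $\partial W$ and is constant outside a thin collar. Then $x$ is concave on $W$. Multiply the metric on the interior of $W$ by $x^{-2}$. The result is complete. By \eqref{eq:conf} its curvature is negative and tends to $-1$ at $\partial W$, so it is pinched. By \eqref{eq:hess}, $1/x$ is a convex exhaustion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:abstract}]
Realize $G$ and $H$ as in Lemma~\ref{lem:par}. Then every $\phi$ is tangential. The subgroup $J$ is convex cocompact, because in a pinched Hadamard manifold the convex hull of a quasi-convex set lies within bounded distance of that set \cite{Bow}. Apply Remark~\ref{rem:sep} and Theorem A. The subgroup $H$ is quasi-convex by part (ii).
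\end{proof}

\subsection{Quaternionic lattices}

\begin{proof}[Proof of Corollary~\ref{cor:sp}]
View $\Sp(n,1)$ as the unitary group of the quaternionic form $|x_1|^2+\dots+|x_n|^2-\sqrt2\,|x_0|^2$. Its symmetric space $X$ is normalized to have curvature in $[-4,-1]$. Let $L$ be a torsion-free finite-index subgroup of the group of matrices with entries in $\Z[\sqrt2][i,j,k]$. By the usual arithmetic construction, $L$ is a cocompact lattice.

Let $\SU(1,1)$ act on the coordinates $x_0,x_1$ by complex matrices. For each finite-index $G<L$, the group $J=G\cap\SU(1,1)$ is likewise cocompact in $\SU(1,1)$. So $J$ is a closed orientable surface group, acting cocompactly on a totally geodesic plane in $X$. It is separable in $G$, since the intersection of a finitely generated linear group with an algebraic subgroup is separable \cite{Ber}. As $L$ is residually finite, we can make the genus of $J$ as large as we like.

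The manifold $X/J$ is homotopy equivalent to a surface. Its tangent bundle is associated to a principal bundle with simply connected structure group $\Sp(n)\times\Sp(1)$, and is therefore trivial.

(i), (ii) If $H$ has $d$ generators, take the genus to be at least $d$, and let $\phi$ be a composition of surjections $J\to F_d\to H$. Then $G'*_\phi H=G'/\ncl{\ker\phi}$ for every $G'$ containing $J$, and $\ker\phi$ is infinite. Part (i) follows from Corollary~\ref{cor:abstract}. In part (ii), $f^*TN$ is pulled back from an orientable bundle over a graph, so it is trivial. Thus $\phi$ is tangential, and we apply Remark~\ref{rem:sep} and Theorem A.

(iii) By Thurston's hyperbolization theorem, there is a closed orientable fibered hyperbolic $3$-manifold whose fiber has the same genus as $J$. Let $H<\Isom(\Hyp^3)$ be the fiber group, which is geometrically infinite. Any isomorphism $\phi:J\to H$ is tangential, since orientable $3$-manifolds are parallelizable. Now $G'*_\phi H=G'$, so Theorem A gives a discrete faithful action of a lattice $G'$ in which $J$ acts as $H$ on a totally geodesic $\Hyp^3$.

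The subgroup $J$ is undistorted in $G'$. Hruska \cite[Theorem 1.5]{Hru} proved that a finitely generated undistorted subgroup of a finitely generated relatively hyperbolic group is relatively quasi-convex. So if the new action of $G'$ were geometrically finite, the action of $J$ would be too, a contradiction.
\end{proof}

\section{Theorem B}\label{sec:B}

For Theorem B we kill infinitely many cyclic subgroups at once. This calls for a collar width that does not depend on the subgroup, and for a construction adding only one dimension. In constant curvature an explicit formula achieves both.

\begin{defB}[$R$-sparse families]
A family of simple closed geodesics in a complete orientable hyperbolic $3$-manifold is \emph{$R$-sparse} if each has length at least $R$, and their closed $R$-tubes are embedded and pairwise disjoint.
\end{defB}

\subsection{Attaching discs along geodesics}

\begin{proposition}\label{prop:discs}
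For every $\eps\in(0,1)$ there is $R$ with the following property. If $\{\gamma_i\}$ is an $R$-sparse family in $M$, then $\pi_1M/\ncl{\gamma_i}$ is the fundamental group of a complete $4$-manifold with curvature in $[-1-\eps,-1+\eps]$. Every closed geodesic of $M$ which misses the $R$-tubes is nontrivial in this quotient.
\end{proposition}

\begin{proof}
Take $R\ge7$. We modify the hyperbolic manifold $M^{(1)}=\R\times_{\cosh t}M$ over each tube. Fix one geodesic, with length $\ell$ and rotational holonomy $\tau\in[-\pi,\pi]$, and let $(r,\theta,z)$ be cylindrical coordinates about it. The functions
\[
x_0=\cosh t\cosh r,\qquad x_1+ix_2=e^{i\theta}\cosh t\sinh r,\qquad x_3=\sinh t
\]
define a point $p$ in the hyperboloid model $B$ of $\Hyp^3$. Over the tube, the metric is $g=|dp|^2+x_0^2dz^2$, and $(\theta,z)$ is identified with $(\theta+\tau,z+\ell)$.

Let $V=\partial_\theta$ and $c=\sqrt{1+(2\pi/\ell)^2}<\sqrt2$. Let $\chi(r)$ be a translate of a fixed cutoff function, equal to $1$ for $r\le R-2$ and to $0$ for $r\ge R-1$. Define
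\[
g'=\Bigl|dp-\chi\frac\tau\ell V\,dz\Bigr|^2+(x_0-c\chi x_3)^2dz^2.
\]
Since $|x_3|/x_0\le1/\cosh r$, the function $x_0-c\chi x_3$ is positive for $r\ge R-2$. Its zero set in $B$ is the hyperbolic plane $\Pi=\{x_0=cx_3\}$. We delete the region where this function is negative.

Where $\chi=1$, let $q$ be obtained by rotating $p$ through the angle $-\tau z/\ell$. Then $(q,z)\in B\times\R/\ell\Z$, and
\[
g'=|dq|^2+\sinh^2 d(q,\Pi)\,\Bigl(\frac{2\pi}\ell\,dz\Bigr)^2.
\]
This is the metric of $\Hyp^4$ in rotational coordinates about the plane $\Pi$. So after collapsing each circle $\{q\}\times\R/\ell\Z$ with $q\in\Pi$ to a point, the metric is smooth and hyperbolic on $\{r\le R-2\}$. Do this for every tube, and call the result $Y$.

It remains to estimate the curvature on $\{R-2\le r\le R-1\}$. With $\omega=x_0\,dz$ we have
\[
g'=\Bigl|dp-\chi\frac\tau\ell\frac V{x_0}\,\omega\Bigr|^2+\Bigl(1-c\chi\frac{x_3}{x_0}\Bigr)^2\omega^2.
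\]
On $B$, we have $\nabla^2x_i=x_ig_B$ and
\[
|dx_0|\le x_0,\qquad|x_3|,\,|dx_3|\le\frac{x_0}{\cosh r},\qquad|V|,\,|\nabla V|,\,|\nabla^2V|=O(x_0).
\]
Also $\log\cosh r=\log x_0-\frac12\log(1+x_3^2)$. It follows that $\omega$, $V/x_0$ and $\chi$ are uniformly bounded in $C^2$ with respect to $g$, while $x_3/x_0$ is $O(e^{-R})$ in $C^2$. Hence $\|g'-g\|_{C^2}=O(e^{-R}+1/\ell)$, and the curvature is within $\eps$ of $-1$ for large $R$.

A path of finite length crosses these transition regions only finitely many times. So it eventually stays outside all the sets $\{r<R-2\}$, or inside a single set $\{r\le R-1\}$. There the metric is bi-Lipschitz to that of a closed subset of $M^{(1)}$ or of $\Hyp^4$, respectively. Thus $Y$ is complete.

Before the circles are collapsed, decreasing $|t|$ deformation retracts the space onto $M$. Collapsing them amounts to attaching a copy of $\Pi\times D^2$ for each $\gamma_i$, along a curve homotopic to $\gamma_i$. This gives the fundamental group. Finally, a closed geodesic missing the tubes is still a closed geodesic in $Y$, so it is not null-homotopic.
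\end{proof}

\subsection{Geodesics in an infinite cyclic cover}

Fix $R$ as in the proposition. By residual finiteness, a closed orientable fibered hyperbolic $3$-manifold has a finite cover $M_0$ with injectivity radius $I>2R$. Let $M$ be the infinite cyclic cover associated to a fibration of $M_0$ with connected fiber. Then $F=\pi_1M$ is a closed surface group.

\begin{lemma}\label{lem:gens}
The group $F$ is normally generated by closed geodesics $\gamma_1,\dots,\gamma_m$, each of which is simple, has length at least $R$, and has an embedded $R$-tube.
\end{lemma}

\begin{proof}
Call a closed geodesic in $M$ \emph{indecomposable} if it does not lie in the normal closure of the strictly shorter ones. The set of lengths is closed and discrete because $M_0$ is compact. By induction on length, the indecomposable geodesics normally generate $F$. Since $F$ is finitely generated, finitely many of them do.

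An indecomposable geodesic $\gamma$ is isometrically embedded, since a shortcut would split it into two shorter loops. Suppose two of its lifts to $\Hyp^3$ are joined by a path of length less than $I$. The projected endpoints are also joined by an arc of $\gamma$ of length less than $I$. The resulting loop has length less than $2I$, so it is null-homotopic, and the two lifts coincide. Hence the $R$-tube is embedded. Finally, $\gamma$ has length at least $2I$.
\end{proof}

Let $\sigma$ be a nontrivial deck transformation of $M$ over $M_0$ such that the $R$-tubes of $\sigma^p\gamma_i$ and $\sigma^q\gamma_j$ are disjoint whenever $p\ne q$. A high power of a generator has this property. We also write $\sigma$ for an automorphism of $F$ representing it, and $\gamma_j$ for an element of $F$ representing that geodesic.

Call $S\subset\Z\times\{1,\dots,m\}$ \emph{admissible} if its projection to $\Z$ is injective. For admissible $S$, Proposition~\ref{prop:discs} applies to the group
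\[
\Gamma_S=F/K_S,\qquad K_S=\ncl{\sigma^p\gamma_j:(p,j)\in S}.
\]
It also shows that
\begin{equation}\label{eq:survive}
\sigma^p\gamma_1\notin K_S\quad\text{whenever $p$ is not in the projection of $S$.}
\end{equation}

\begin{proof}[Proof of Theorem B]
By Lemma~\ref{lem:ext}, it suffices to treat $n=4$. For a set $T$ of positive integers, consider the admissible set
\[
S(T)=\{((mk+j)!,\,j):k\ge1,\ 1\le j\le m\}\ \cup\ \{(-p,1):p\in T\}.
\]
By \eqref{eq:survive}, for $p\ge1$ we have $\sigma^{-p}\gamma_1\in K_{S(T)}$ if and only if $p\in T$.

(i) Let $\psi$ be a homomorphism from $F$ to a finite group which kills $K_{S(T)}$. There are only finitely many homomorphisms from $F$ to this group, so $\psi\circ\sigma^q=\psi$ for some $q\ge1$. For large $k$, the number $(mk+j)!$ is divisible by $q$, and therefore $\psi(\gamma_j)=1$ for every $j$. By Lemma~\ref{lem:gens}, $\psi$ is trivial. So $\Gamma_{S(T)}$ has no proper subgroup of finite index.

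The kernels $K_{S(T)}$ are pairwise distinct, and $F$ has only countably many homomorphisms to any countable group. So these groups fall into continuum many isomorphism classes.

(ii) Take $T$ recursively enumerable but not recursive. A word representing $\sigma^p\gamma_j$ can be computed from $p$ and $j$. Hence $\Gamma_{S(T)}$ is recursively presented, and a solution to its word problem would decide membership in $T$.

(iii) Take $S=\{(p,1):p\ge0\}$. Then $\sigma(K_S)=K_{S'}\subset K_S$, where $S'=\{(p,1):p\ge1\}$. So $\sigma$ induces a surjection $\Gamma_S\to\Gamma_S$. Its kernel contains $\sigma^{-1}\gamma_1$, which is nontrivial by \eqref{eq:survive}.
\end{proof}

\end{document}
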